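\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\so}{{\mathfrak{so}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newenvironment{proof}[1][Proof]{\noindent {\bf #1.}}{ \hfill $\Box$\\ }

\title{On Sina\u{\i}\ billiards with many particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a gas of $N$ hard balls on a flat table with spherical scatterers is hyperbolic and Bernoulli. This holds for every $N$, every dimension $d \geq 2$ and all masses, up to a density that does not depend on $N$, with finitely many radii excepted. The scatterers may overlap, so this proves Boltzmann's ergodic hypothesis for closed containers with dispersing walls. The main step applies to every cylindric billiard: along a rich enough collision sequence, hyperbolicity fails only in codimension two. It also gives non-zero Lyapunov exponents for $N$ discs in a rectangle.
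\end{abstract}

\section{Introduction}

The statistical theory of one particle moving among dispersing scatterers is very detailed. Ergodicity goes back to Sina\u{\i} \cite{S70}, Young towers give exponential mixing of the collision map \cite{Young98}, and for finite horizon the flow mixes exponentially too \cite{BDL}; see \cite{DL} for a survey. Bruin \cite{Bruin} carried the tower construction over to tables with horns, and so obtained mechanical models with any prescribed polynomial tail. All these results rest on the fact that each collision disperses in every direction. This fails as soon as several particles share the table. A collision is then neutral for the particles not involved in it, and groups of particles can ignore each other for arbitrarily long times.

For several particles the first question is Boltzmann's ergodic hypothesis. On an \emph{empty} torus it was settled in a long series of papers, including \cite{SC,KSS91,Sim92,SSz99,Sim02,Sim09}, and completed by Sim\'anyi \cite{Sim13}. Much less is known once there are walls or scatterers. Ergodicity holds for two balls in a box \cite{Sim99} or in certain polygons \cite{BTr}, and for balls that are each confined to their own cell \cite{BLPS}. For $N \geq 3$ balls that move freely over such a table, we know of no proof of ergodicity, or even of hyperbolicity. On the empty torus one group of particles can be translated against the others without changing the motion of either group, and the proofs depend on this. Scatterers destroy that symmetry.

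Our aim is to prove the ergodic hypothesis on tables with scatterers. Let $\T = \R^d/\Lambda$ be a flat torus, $d \geq 2$. We assume that
\begin{itemize}
\item there are finitely many closed round scatterers, possibly none; they may overlap, but none contains another;
\item there are $N$ particles, which are balls of radius $r$ with arbitrary masses $m_i > 0$, and all collisions are elastic;
\item the energy is fixed; if there are no scatterers, then $N \geq 2$, the total momentum is zero, and translations are factored out.
\end{itemize}
With the inner product $\sum_i m_i \langle u_i, w_i\rangle$ on $\R^{Nd}$, this system is a \emph{cylindric billiard}: a point moves in a flat torus from which finitely many spherical cylinders have been removed. We write $D$ for the dimension of that torus, so here $D = Nd$ or $D = (N-1)d$. The \emph{base space} $L \subset \R^D$ of a cylinder is the orthogonal complement of its axis, and we always require $\dim L \geq 2$.

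Let $\cQ$ be a connected component of the configuration space, and $\phi^t$ the flow on $M = \cQ \times S^{D-1}$ with its Liouville measure. We impose two conditions.
\begin{itemize}
\item[(A1)] The radius is \emph{non-critical}: at each point of $\R^{Nd}$, the outer normals of the cylinders whose boundary passes through that point lie in an open half-space.
\item[(A2)] If there are scatterers, then $\cQ$ contains a \emph{sparse} configuration. This means that the closed balls of radius $2r$ around the centers are embedded, disjoint, and contained in one component $\cT$ of the set of points at distance more than $r$ from the scatterers.
\end{itemize}

\begin{theorem}\label{thm:main}
Under (A1) and (A2), the flow $\phi^t$ on $M$ has non-zero Lyapunov exponents transverse to the flow direction, and it is ergodic and Bernoulli.
\end{theorem}

Condition (A1) excludes only finitely many radii in any bounded interval, and (A2) allows a density that is independent of $N$. If the table is connected and $r$ is small, both conditions hold and $\cQ$ is the whole configuration space. Overlapping scatterers can enclose a bounded region. The theorem therefore covers a gas in a closed container whose walls curve inwards, for instance a box with slightly bent faces. The case without scatterers is Sim\'anyi's theorem \cite{Sim13}. Our induction needs it, and we prove it along the way.

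An orbit segment is \emph{sufficient} if no parallel displacement of its initial point, other than along the orbit, leaves its velocities unchanged to first order. Following Sim\'anyi \& Sz\'asz \cite{SSz00}, call a block of consecutive collisions \emph{transitive} if the Lie algebra $\fh$ generated by the rotation algebras $\so(L)$ of its base spaces satisfies $\fh v = v^\perp$ for all $v \neq 0$.

\begin{theorem}\label{thm:codim}
In any cylindric billiard, fix a sequence of collisions that consists of at least $2(D-1)$ transitive blocks. Among the phase points that follow this sequence regularly, the non-sufficient ones form an analytic set of codimension at least two.
\end{theorem}

For hard balls on the torus, codimension one was obtained in \cite{SSz99,Sim02}. The possibility that hypersurfaces of non-sufficient points remain was the main obstacle in \cite{Sim09,Sim13}. Theorem~\ref{thm:codim} shows that there are none. It also applies to flat walls.

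\begin{theorem}\label{thm:rect}
For $N \geq 3$ discs of any common radius and arbitrary masses in a rectangle, almost every orbit is sufficient. In particular, the Lyapunov exponents transverse to the flow are non-zero almost everywhere.
\end{theorem}

We do not prove ergodicity for flat walls. The difficulty is the set of orbits whose collision normals become asymptotically parallel to a wall, which we cannot show to be negligible on the singularity manifolds. Nor do we obtain mixing rates.

Section~\ref{sec:cyl} recalls the local ergodic theorem and proves Theorem~\ref{thm:codim}. Section~\ref{sec:split} treats the orbits that eventually stop producing transitive blocks. It takes the place of the ball-avoiding theorems of \cite{KSS91,Sim92,Sz00}, from which we borrow the idea of varying the relative velocity of two groups. Theorems~\ref{thm:main} and~\ref{thm:rect} are proved in Section~\ref{sec:flow}.
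\\[3mm]
\noindent {\bf Notation:}
$P_L$ is the orthogonal projection onto $L$, and $\Lambda^*$ is the dual lattice. All sets of phase points below are invariant under rescaling of the velocity, so we allow arbitrary speeds whenever convenient. Phase points are taken between collisions. On a submanifold, ``almost every'' refers to its own volume.

\section{Billiards with cylindric scatterers}\label{sec:cyl}

\subsection{Conditions for local ergodicity}\label{sec:let}

A collision is \emph{regular} if it is transversal and involves one cylinder only, and \emph{singular} otherwise. A collision that is singular for two reasons counts twice. An orbit segment is regular if all its collisions are.

During a free flight of duration $t$, a variation $(\delta q,\delta v)$ becomes $(\delta q + t\,\delta v, \delta v)$. At a regular collision with base space $L$ and reflection $R$, it becomes
$$
\big(R\,\delta q,\ R(\delta v + K \delta q)\big), \qquad K = K^* \geq 0, \quad \ker K = \{ u : P_L u \in \R\, P_L v\},
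$$
see \cite{SC}. Thus $\langle \delta q, \delta v\rangle$ increases by $t|\delta v|^2$ and by $\langle K\delta q,\delta q\rangle$ respectively. A vector $n \in \R^D$ is \emph{neutral} for a regular segment if the variation $(n,0)$ keeps $\delta v = 0$ throughout. The neutral space contains $v$, and the segment is sufficient exactly if this space is one-dimensional. An orbit is sufficient if it contains a regular sufficient segment. The formulas above give:
\begin{itemize}
\item[(N1)] A neutral vector is constant during flights. At each collision it satisfies $P_L n \in \R\, P_L v$ and is replaced by $Rn$.
\item[(N2)] A variation with $\delta v = 0$ at both ends of a segment is neutral on it.
\end{itemize}

We use the following known results on cylindric billiards satisfying (A1).
\begin{enumerate}
\item The number of collisions per unit time is bounded \cite{BFK}.
\item The points whose orbit has a singular collision lie in countably many analytic submanifolds of positive codimension. Those with two or more singular collisions lie in countably many submanifolds of codimension at least two \cite[Lemma 4.1]{KSS90}.
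\item {\bf Local ergodic theorem} \cite{SC,KSS90,BCST}. Assume the \emph{Chernov--Sina\u{\i} Ansatz}: on each hypersurface formed by orbits that have just left a singular collision, almost every point has a sufficient forward orbit. Suppose that the orbit of $x$ has at most one singular collision, and that its forward or backward half is regular and sufficient. Then a neighborhood of $x$ lies, up to a null set, in one ergodic component. (The algebraicity required in \cite{BCST} holds because the boundaries are quadrics.)
\item If almost every orbit is sufficient, then the Lyapunov exponents transverse to the flow are non-zero \cite{SC,Woj}; this does not use (A1). If the flow is also ergodic, then it is Bernoulli \cite{CH,OW}.
\end{enumerate}

We add two comments on our own conditions.
\begin{itemize}
\item[ad (A1).] Write each constraint as $f \geq r$, where $f$ is half the distance between two lifted centers, or the distance from a center to a lifted scatterer. If (A1) fails at $x$, then $0$ is a convex combination of the gradients of some functions $f$ that equal $r$ at $x$. For a fixed collection of such functions, these pairs $(x,r)$ form a semi-algebraic set, and $r$ is constant along every $C^1$ curve in it. Hence only finitely many $r$ in a bounded interval are critical. Below the smallest critical radius, a pseudo-gradient flow of $\min f$ shows that the configuration space over a connected table is connected, as in \cite{BBK}.
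\item[ad (A2).] Both conditions are inherited when we delete particles, or delete all scatterers, and pass to the component determined by $\cQ$.
\end{itemize}

\subsection{Neutral vectors on hypersurfaces}

The idea is to view a neutral vector $n$ together with the velocity $v$ as a point of the symplectic space $\R^D \times \R^D$ with form $\omega = dn \wedge dv$. For $A \in \so(D)$, the function $H_A(n,v) = \langle n, Av\rangle$ generates the rotations $(e^{tA}n, e^{tA}v)$, and $\{H_A,H_B\} = \pm H_{[A,B]}$.
\\

\begin{proof}[Proof of Theorem~\ref{thm:codim}]
Non-sufficiency is an analytic rank condition, so it suffices to show that it cannot hold on a hypersurface $J$. Suppose that it does. We allow all speeds, so $\dim J = 2D-1$.

Number the free flights of the sequence, and let $v_j$ be the velocity on the $j$-th flight. For an interval $I$ of flights, let $\cN_I(x)$ be the neutral space of the corresponding segment. After shrinking $J$, all these spaces have constant dimension on $J$.

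Start with the single flight after the first $D-1$ blocks, and add one block on each side, $D-1$ times. This gives $D$ nested intervals. Their neutral dimensions are non-increasing and lie in $\{2,\dots,D\}$, so two consecutive ones agree. Hence there are flights $a < a' \leq b' < b$ such that $[a,a']$ and $[b',b]$ each span a transitive block, and for some $k \geq 2$,
\begin{equation}\label{eq:stable}
\dim \cN_{[j,l]} = k \qquad \text{for all } j \in [a,a'],\ l \in [b',b].
\end{equation}
Let
$$
\cX = \{ (x,n) : x \in J,\ n \in \cN_{[a,b]}(x)\}, \qquad \dim \cX = 2D-1+k.
$$
For $j \in [a,b]$, define $G_j : \cX \to \R^D \times \R^D$ by $G_j(x,n) = (n_j,v_j)$, where $n_j$ is the neutral vector on the $j$-th flight. We work near a point $(x_0,n_0)$ at which $n_0$ is not parallel to the velocity, and at which all maps $G_j$ and all forms $G_j^*\omega$ have locally constant rank. Let $X_j$ be the image of $G_j$, as a germ of a submanifold.

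\medskip\noindent{\bf Step 1: the form $G_j^*\omega$ does not depend on $j$.}
Let $L$ be the base space of the collision between flights $j$ and $j+1$. Since $\dim L \geq 2$, there is a rotation $g(x) \in SO(L)$, depending smoothly on $x$, with $g v_j = v_{j+1}$. By (N1) we also have $g n_j = n_{j+1}$, and
\begin{equation}\label{eq:moment}
H_A = 0 \text{ on } X_j \qquad \text{for all } A \in \so(L).
\end{equation}
Therefore
$$
\langle n_{j+1}, dv_{j+1}\rangle = \langle n_j, dv_j\rangle + \langle n_j, g^{-1}dg\, v_j\rangle = \langle n_j, dv_j\rangle .
$$
Taking exterior derivatives proves the claim. Call this form $\Omega$, and let $2p$ be its rank.

\medskip\noindent{\bf Step 2: the $X_j$ are coisotropic along a whole block.}
The restriction of $\omega$ to $X_j$ has rank $2p$. Its kernel $TX_j \cap (TX_j)^\omega$ has dimension at most $2D - \dim X_j$. So
\begin{equation}\label{eq:upper}
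\dim X_j \leq D+p,
\end{equation}
with equality exactly if $X_j$ is coisotropic.

Now take $j \in [a,a']$ and $l \in [b',b]$. Both $\ker dG_j$ and $\ker dG_l$ lie in $\ker \Omega$, which has dimension $\dim\cX - 2p$. A vector in their intersection has $\delta v_j = \delta v_l = 0$ and $\delta n_j = 0$. It is therefore determined by $\delta q_j$, which lies in $\cN_{[j,l]}$ by (N2). By \eqref{eq:stable}, the intersection has dimension at most $k$. Hence
$$
(\dim \cX - \dim X_j) + (\dim \cX - \dim X_l) \leq \dim\cX - 2p + k,
$$
that is,
$$
\dim X_j + \dim X_l \geq 2(D+p) - 1 .
$$
By \eqref{eq:upper}, at least one of $X_j$ and $X_l$ is coisotropic. This holds for every such pair $(j,l)$. So either all $X_j$ with $j \in [a,a']$ are coisotropic, or all $X_l$ with $l \in [b',b]$ are. From now on $j$ runs over a block where this is the case.

\medskip\noindent{\bf Step 3: a conserved Lie algebra.}
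Put $\fh_j = \{ A \in \so(D) : H_A = 0 \text{ on } X_j\}$. A function that vanishes on a coisotropic submanifold has its Hamiltonian vector field tangent to it. Thus $\fh_j$ is a Lie algebra, and its small rotations preserve $X_j$. By \eqref{eq:moment} it contains $\so(L)$.

Let $g_0 = g(x_0)$. Then
$$
g_0^{-1} G_{j+1}(x,n) = \big(g_0^{-1} g(x)\big)\, G_j(x,n) \in X_j,
$$
because $g_0^{-1}g(x)$ is a small rotation in $SO(L)$. So $X_{j+1} \subset g_0 X_j$. Both have dimension $D+p$, so they are equal. Since $g_0 \in \exp \so(L) \subset \exp \fh_j$, we get
$$
\fh_{j+1} = \mathrm{Ad}(g_0)\fh_j = \fh_j .
$$
Thus a single Lie algebra $\fh$ contains $\so(L)$ for all collisions of the block. The block is transitive, so $n_j$ is orthogonal to $\fh v_j = v_j^\perp$. This means that $n_j$ is parallel to $v_j$, contrary to the choice of $n_0$.
\end{proof}

\subsection{Transitive blocks for hard balls}

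The \emph{graph} of a block has the particles as vertices and the colliding pairs as edges. The next lemma is a special case of the criterion in \cite{SSz00}.

\begin{lemma}\label{lem:trans}
In the setting of Theorem~\ref{thm:main}, a block is transitive if its graph is connected and, in case there are scatterers, it contains a collision with one of them.
\end{lemma}

\begin{proof}
In the coordinates $\sqrt{m_i}\,x_i$ we have $\R^D = U \otimes \R^d$, where $U$ is $\R^N$ or a hyperplane in it. Each base space is $w \otimes \R^d$, with $w = e_i/\sqrt{m_i} - e_j/\sqrt{m_j}$ or $w = e_i$. The vectors $w$ of the block span $U$. They can be ordered so that each one after the first is non-orthogonal to an earlier one.

Identify a coordinate plane of $\R^d$ with $\C$. Then $\fh$ contains the operators $i ww^*$ on $U \otimes \C$, and these generate $\fu(U \otimes \C)$. To see this, suppose that $\fu(U_1) \subset \fh$, and that $w = w'+w''$ with $0 \neq w' \in U_1$ and $0 \neq w'' \perp U_1$. Two brackets with $i\,\mathrm{Id}_{U_1}$ isolate the off-diagonal part of $iww^*$. Hence $iw''w''^* \in \fh$, and further brackets with $\fu(U_1)$ give all off-diagonal terms. So $\fu(U_1 + \C w) \subset \fh$.

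Let $n \perp \fh v$, and write $v = (v^1,\dots,v^d)$ with $v^\alpha \in U$. By the above, $(n^\alpha,n^\beta)$ is a real multiple of $(v^\alpha,v^\beta)$ whenever the latter is non-zero. Fixing $\alpha$ with $v^\alpha \neq 0$ and varying $\beta$ gives $n \in \R v$.
\end{proof}

\section{The split flows}\label{sec:split}

\subsection{Three ways to split}

Suppose that a regular forward orbit does not contain infinitely many disjoint transitive blocks. By Lemma~\ref{lem:trans}, from some time on it avoids one of the following collections of cylinders. Deleting that collection defines a \emph{split flow}.
\begin{itemize}
\item[(I)] There are scatterers, the particles are divided into two groups, and the cylinders between the groups are deleted. Let $Y_1,Y_2$ be the unit speed phase spaces of the two groups on the table.
\item[(II)] There are scatterers, and all cylinders that belong to them are deleted. Let $Y_1$ be the phase space of the $N$ particles on the empty torus, and $Y_2$ a point. Let $z \in \T$ be the position of the first particle, and $V \in \R^d$ the velocity of the center of mass.
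\item[(III)] There are no scatterers, and the cylinders between two groups are deleted. Let $Y_1,Y_2$ be the phase spaces of the groups on the empty torus. Let $z = x_i - x_j$ for a fixed particle from each group, and let $V$ be the relative velocity of the two centers of mass.
\end{itemize}
The phase space of one particle on the empty torus is a point. A phase point is now described by $y = (y_1,y_2) \in Y_1 \times Y_2$ and a parameter $\theta$, where
$$
\theta = (\lambda_1,\lambda_2) \ \text{ in case (I)}, \qquad \theta = (\lambda_1,\lambda_2,z,V) \ \text{ in cases (II) and (III)}.
$$
Here $\lambda_i$ is the speed in $Y_i$, and it is omitted if $Y_i$ is a point. These are analytic coordinates outside the sets $\{\lambda_i = 0\}$, which have codimension at least two.

Under the split flow the $\lambda_i$ and $V$ are constant, and $y$ moves by the product $\psi_t = \psi^1_{\lambda_1 t} \times \psi^2_{\lambda_2 t}$ of the two subsystems. In cases (II) and (III),
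\begin{equation}\label{eq:z}
\dot z = V + u(\psi_t y),
\end{equation}
where $u$ is bounded, depends on the $\lambda_i$, and changes sign under time reversal. In these cases there is also an open ball $B \subset \T$ such that $z \in B$ places the configuration inside a deleted cylinder.

We prove Theorem~\ref{thm:main} by induction on $N$, first without and then with scatterers. {\bf So we assume from now on that $\psi^1$ and $\psi^2$ are Bernoulli or trivial.} We write $\mu_i$ for the Liouville measure on $Y_i$.

For each split flow, let $F$ be the set of points whose split orbit does not enter the interior of a deleted cylinder at any positive time up to which it is regular. This set is closed. Every regular forward orbit of $\phi^t$ with only finitely many disjoint transitive blocks eventually lies in one of these finitely many sets $F$.

\subsection{Almost every orbit, all parameters}

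\begin{lemma}\label{lem:dense}
For almost every $y$, the forward orbit $\{\psi_t y\}$ is regular and dense in $Y_1 \times Y_2$ for \emph{all} $\lambda_1,\lambda_2 > 0$.
\end{lemma}

\begin{proof}
We may assume that neither factor is a point. Fix non-empty open sets $U_i \subset Y_i$ and $C > 1$. It suffices to show that for almost every $y$, the orbit visits $U_1 \times U_2$ for $\lambda_1 = 1$ and every $\lambda_2 = c \in [1/C,C]$.

Choose non-empty open sets $U \subset U' \subset U_2$ and $\tau > 0$ such that $\psi^2_t U \subset U'$ and $\psi^2_t U' \subset U_2$ for $|t| \leq C\tau$. Fix $y_2$ whose orbit visits $U$ with frequency $\mu_2(U) =: 2\kappa$, and put
$$
S(n,c) = \{ 1 \leq s \leq n : \psi^2_{cs\tau} y_2 \in U'\}.
$$
For large $n$ we have $\# S(n,c) \geq \kappa n$, uniformly in $c$. If $|c-c'| \leq 1/n$, then $\psi^2_{cs\tau}y_2 \in U_2$ for all $s \in S(n,c')$. So for each $n$ only $O(n)$ sets $S = S(n,c')$ have to be considered. With $T = \psi^1_\tau$, we must show that for almost every $y_1$ and all large $n$, each of them contains some $s$ with $T^s y_1 \in U_1$.

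Since $T$ is a K-automorphism, there is an increasing filtration $\cF_l = T^{-l}\cF_0$ that generates as $l \to \infty$ and becomes trivial as $l \to -\infty$. Put $f = 1_{U_1} - \mu_1(U_1)$ and $g_l = E(f|\cF_l) - E(f|\cF_{l-1})$. Choose $\ell$ so large that $h = f - \sum_{|l| \leq \ell} g_l$ satisfies $\|h\|_1 < \kappa\mu_1(U_1)/3$.

For each $l$, the functions $g_l \circ T^s$ are martingale differences bounded by $2$. Azuma's inequality gives
$$
\mu_1\Big( \Big|\sum_{s \in S} g_l \circ T^s\Big| > n^{2/3} \Big) \leq 2e^{-n^{1/3}/8}.
$$
Apply the Borel--Cantelli lemma to these events, and Birkhoff's theorem to $|h|$. For almost every $y_1$, all large $n$ and all our sets $S$, we obtain
$$
\Big|\sum_{s \in S} f(T^s y_1)\Big| \leq (2\ell+1)n^{2/3} + \tfrac23 \kappa\mu_1(U_1)\, n < \#S \cdot \mu_1(U_1).
$$
Hence $T^s y_1 \in U_1$ for some $s \in S$.
\end{proof}

In cases (II) and (III), fix a real trigonometric polynomial $\chi$ on $\T$ that has positive mean and is non-positive outside $B$. Let $\cE \subset \Lambda^*$ be its finite set of non-zero frequencies. We call the hyperplanes $\{\langle e,V\rangle = 0\}$, $e \in \cE$, \emph{resonant}. In case (I) there are no resonant hyperplanes.

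\begin{lemma}\label{lem:all}
For almost every $y$, we have $(y,\theta) \notin F$ for every non-resonant $\theta$.
\end{lemma}

\begin{proof}
Take $y$ as in Lemma~\ref{lem:dense}. In case (I), the states in which the two groups overlap form an open subset of $Y_1 \times Y_2$. It is non-empty, as the proof of Lemma~\ref{lem:sweep} below shows, so the orbit of $y$ visits it.

In cases (II) and (III), fix a non-resonant $\theta$ and $e \in \cE$. Consider the unitary group
$$
{\mathcal U}_t f = \exp\Big(2\pi i \int_0^t \langle e, u \circ \psi_s\rangle\, ds\Big)\, f \circ \psi_t
$$
on $L^2(Y_1 \times Y_2)$. Suppose that ${\mathcal U}_t f = e^{i\beta t} f$ with $f \neq 0$. Then $|f|$ is constant by ergodicity. If $\iota$ denotes time reversal, then $u \circ \iota = -u$ gives ${\mathcal U}_t (f \circ \iota) = e^{-i\beta t} f \circ \iota$. So $f/(f \circ \iota)$ is an eigenfunction of $\psi_t$ with frequency $2\beta$. Since $\psi_t$ is mixing, $\beta = 0$.

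As $\langle e,V\rangle \neq 0$, the mean ergodic theorem and \eqref{eq:z} now give
$$
A^e_T := \frac1T \int_0^T e^{2\pi i \langle e, z(t)-z(0)\rangle}\, dt \to 0 \quad \text{in } L^2(Y_1 \times Y_2).
$$
So for some $T$ there is a point of $Y_1 \times Y_2$, regular on $[0,T]$, at which
$$
\sum_{e \in \cE} |\hat\chi(e)|\,|A^e_T| < \hat\chi(0).
$$
This inequality persists on a neighborhood. For orbits starting in that neighborhood, $\int_0^T \chi(z(t))\,dt > 0$ whatever the value of $z(0)$, and therefore $z(t) \in B$ at some time. The dense orbit of $y$ enters the neighborhood.
\end{proof}

\subsection{Exceptional orbits, almost all parameters}

\begin{lemma}\label{lem:sweep}
Consider points $y = (y_1,y_2)$ for which both forward orbits are regular.
\begin{itemize}
\item[(a)] In cases (II) and (III), for every such $y$ and all $\lambda_1,\lambda_2,z$, the set of $V$ with $(y,\theta) \in F$ is null.
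\item[(b)] In case (I), there is a set of full measure in $Y_1$ such that, for $y_1$ in this set and all $y_2$ and $\lambda_2$, the set of $\lambda_1$ with $(y,\theta) \in F$ is null.
\item[(c)] In case (I), for each open interval $I \subset (0,\infty)$ there is a closed nowhere dense set $E_1 \subset Y_1$ with the following property. If $(y,\lambda_1,\lambda_2) \in F$ for some $\lambda_2$ and all $\lambda_1 \in I$, then $y_1 \in E_1$.
\end{itemize}
Parts (b) and (c) also hold with the two groups interchanged.
\end{lemma}

\begin{proof}
(a) By \eqref{eq:z}, $z(t) - tV$ does not depend on $V$. So in any ball of velocities $V$, the proportion for which $z(t) \in B$ tends to $\mathrm{vol}(B)/\mathrm{vol}(\T)$ as $t \to \infty$. The set in question therefore has no density points.

(b) Place the first group in the sparse configuration from (A2), and move one of its particles while the others stay fixed. This particle can reach every point of $\cT$ outside the closed $2r$-balls around the others, because removing these disjoint balls does not disconnect $\cT$. Hence for every $p \in \overline{\cT}$, some state in $Y_1$ has a center at distance less than $2r$ from $p$. By compactness there are non-empty open sets $U_1,\dots,U_s \subset Y_1$ such that, for each $p \in \overline{\cT}$, one of them consists entirely of such states.

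Call $y_1$ \emph{typical} if its forward orbit is regular and visits each $U_k$ with frequency $\mu_1(U_k)$. Almost every $y_1$ is typical. At any time $t$, a fixed particle of the second group is at some point of $\overline{\cT}$. So there is $k = k(t)$ such that $\psi^1_{\lambda_1 t}y_1 \in U_k$ forces an overlap. For typical $y_1$ and any interval $I$, the proportion of $\lambda_1 \in I$ with $\psi^1_{\lambda_1 t}y_1 \in U_k$ tends to $\mu_1(U_k)$ as $t \to \infty$. Again the set in question has no density points.

(c) For typical $y_1$ there is $t$ such that $\{\psi^1_{\lambda t}y_1 : \lambda \in I\}$ meets every $U_k$. This remains true on a neighborhood of $y_1$. Let $E_1$ be the complement of the union of these neighborhoods.
\end{proof}

\subsection{Sufficiency on hypersurfaces}

Call an orbit of $\phi^t$ \emph{drifting} if it is regular for all times, is an orbit of a split flow of type (II) or (III), and lies in a resonant hyperplane of that split flow. The corridors of an infinite horizon table are examples.

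\begin{prop}\label{prop:hyp}
Let $J \subset M$ be an analytic hypersurface. For almost every $x \in J$ with a regular forward orbit, either this forward orbit is sufficient or the orbit of $x$ is drifting.
\end{prop}

\begin{proof}
There are countably many finite collision sequences. By Theorem~\ref{thm:codim}, almost every $x \in J$ with infinitely many disjoint transitive blocks is therefore sufficient. Every other point with a regular forward orbit satisfies $\phi^T x \in F$ for some split flow and some rational $T$, and $\phi^T$ is an analytic diffeomorphism near $x$. Replacing $J$ by pieces of its images, we are left to consider the points of $J \cap F$ with regular forward orbit, where $J$ is connected. The forward orbit of such a point is also its split orbit.

\medskip\noindent{\bf Case 1: $J$ is not contained in a resonant hyperplane.}
We show that these points form a null set. Suppose that the projection $J \to Y_1 \times Y_2$ is a submersion somewhere. By analyticity it is then a submersion almost everywhere, and Lemma~\ref{lem:all} applies.

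Otherwise every tangent hyperplane of $J$ contains all $\theta$-directions. So locally $J = J' \times \Theta$, where $J' \subset Y_1 \times Y_2$ is a hypersurface and $\Theta$ is an open set of parameters. In cases (II) and (III) we conclude by Lemma~\ref{lem:sweep}(a) and Fubini's theorem. In case (I), the projection of $J'$ to one of the factors, say $Y_1$, is a submersion almost everywhere. We then conclude by Lemma~\ref{lem:sweep}(b).

\medskip\noindent{\bf Case 2: $J$ is contained in a resonant hyperplane $H$.}
For fixed $\lambda_1,\lambda_2,V$, the split flow preserves the finite measure $\mu_1 \times \mu_2 \times dz$. By Poincar\'e recurrence, for almost every point of $F \cap H$ the split orbit is regular and avoids the interiors of the deleted cylinders at all times, positive and negative.

If such an orbit touches a deleted cylinder, then its coordinate $z$ lies on the boundary of a ball of values of $z$ whose orbits enter that cylinder. So $z$ is not a density point of the set of values that avoid it. Hence almost none of these orbits touch a deleted cylinder, and almost all of them are drifting.
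\end{proof}

\section{The billiard flow}\label{sec:flow}

\subsection{Ergodicity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cH \subset M$ be the union of the finitely many resonant hyperplanes of all split flows. It contains all drifting orbits. Foliating $M$ locally by hypersurfaces, we see from Proposition~\ref{prop:hyp} that almost every orbit is sufficient.

Next apply the proposition to a hypersurface of orbits leaving a singular collision. Almost every point on it has a regular forward orbit, by item 2 of Section~\ref{sec:let}, and none is drifting. So the Ansatz holds, and the local ergodic theorem is available. By item 4, it remains to prove ergodicity.

Let $W$ be the set of points that have no neighborhood contained, up to a null set, in one ergodic component. It is closed, and invariant under time reversal and along regular orbit segments. By the local ergodic theorem it is null. Each point outside $W$ determines an ergodic component, which we call its \emph{color}. The color is locally constant. Since $W$ is null,
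\begin{equation}\label{eq:sep}
\text{if an open set $O$ meets $W$, then $O \setminus W$ carries at least two colors.}
\end{equation}

\medskip\noindent{\bf Step 1: if $W$ contains an analytic hypersurface $J$, then almost every point of $J$ is drifting.}
By item 2, almost every $x \in J$ has at most one singular collision. So its forward or its backward orbit is regular. That half orbit cannot be sufficient, because then $x \notin W$ by the local ergodic theorem. Now apply Proposition~\ref{prop:hyp} and its time reversal.

\medskip\noindent{\bf Step 2: every analytic submanifold $Z$ of positive codimension meets $W' := W \setminus \cH$ in a meager subset of $W'$.}
Cover $Z$ by countably many compact pieces. If the claim fails, one of them contains a non-empty relatively open subset of $W'$. So there is a coordinate ball $O$, disjoint from $\cH$, in which $Z$ is a flat disc and $\emptyset \neq W \cap O \subset Z$. By \eqref{eq:sep}, $O \setminus W$ is disconnected. This forces $Z$ to be a hypersurface with $Z \cap O \subset W$. By Step 1 it then meets $\cH$, a contradiction.

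\medskip\noindent{\bf Step 3: $W'$ is empty.}
Suppose not. The set $W'$ is locally compact, so Baire's theorem applies to it. By Step 2, its points with a singular orbit form a meager subset. The remaining points are non-sufficient. By Theorem~\ref{thm:codim} and Step 2, those with infinitely many disjoint transitive blocks also form a meager subset. All other points of $W'$ eventually lie in one of the closed sets $F$.

Hence there are an open set $O$ meeting $W'$, a time $T$ and a split flow such that $\phi^T$ is regular on $O$ and $\phi^T(W \cap O) \subset F$. By Step 2 we may shrink $O$ so that $\phi^T O$ misses $\cH$ and the sets $\{\lambda_i = 0\}$. Replace $O$ by $\phi^T O$, allow all speeds, and shrink again. We obtain a product of balls
$$
O = O_1 \times O_2 \times \Theta \qquad \text{with} \qquad \emptyset \neq W \cap O \subset F,
$$
where $O_i \subset Y_i$ and $\Theta$ consists of non-resonant parameters.

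By Lemma~\ref{lem:all}, for almost every $y \in O_1 \times O_2$ the connected set $\{y\} \times \Theta$ misses $W$, so it has a single color. Suppose that $(y_0,\theta_0) \in O \setminus W$. Then for almost every $y$ near $y_0$, the whole set $\{y\} \times \Theta$ has the color of $(y_0,\theta_0)$. By \eqref{eq:sep}, the set $\{y_0\} \times \Theta$ therefore misses $W$. This shows that
$$
W \cap O = W_0 \times \Theta \qquad \text{for some } W_0 \subset O_1 \times O_2 .
$$
By Step 2, points with a regular orbit are dense in $W \cap O$. They lie in $F$, so their split forward orbits are regular too. Thus the points $y$ for which both forward orbits are regular are dense in $W_0$.

In cases (II) and (III), the existence of one such $y$ contradicts Lemma~\ref{lem:sweep}(a).

In case (I), Lemma~\ref{lem:sweep}(c), applied to both groups, gives closed nowhere dense sets $E_1,E_2$ with $W_0 \subset E_1 \times E_2$. The set
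$$
\big((O_1 \setminus E_1) \times O_2\big) \cup \big(O_1 \times (O_2 \setminus E_2)\big)
$$
is connected and dense in $O_1 \times O_2$, and it misses $W_0$. So $O \setminus W$ has a single color, contrary to \eqref{eq:sep}. Hence $W \subset \cH$.

\medskip\noindent{\bf Step 4: crossing the resonant hyperplanes.}
These hyperplanes cut the sphere of velocities into finitely many chambers. By Step 3, the product of the interior of $\cQ$ with an open chamber has a single color. It remains to show that two chambers with a common facet have the same color. For this it suffices to find a point outside $W$ whose velocity lies in the interior of that facet.

The hyperplane of the facet comes from exactly one split flow. Indeed, there is only one of type (II), and in case (III) the linear form $\langle e,V\rangle$ determines the two groups. Some face of $\cQ$ belongs to a cylinder deleted in this split flow, since moving $z$ towards $B$ from a generic configuration runs into such a face. Take a generic velocity in the facet, and a point of this face at which the velocity is transversal to the face.

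Nearby we find an open piece of the hyperplane in which every orbit hits this face in the immediate future or past. None of these orbits is drifting. By Step 1, this piece is not contained in $W$. So all chambers have the same color, and $\phi^t$ is ergodic.
\end{proof}

\subsection{Discs in a rectangle}

Reflections in the walls unfold the rectangle of centers to a torus. The discs then form a cylindric billiard with $D = 2N$ and cylinders
$$
C_{ij}^\sigma = \{ \mathrm{dist}(x_i,\sigma x_j) < 2r\}, \qquad \sigma = \mathrm{diag}(\pm1,\pm1).
$$
The axis of $C_{ij}^\sigma$ is $\{u : u_i = \sigma u_j\}$. We use the criterion of Sim\'anyi \& Sz\'asz \cite{SSz00}: a family of base spaces is transitive unless there is a non-trivial orthogonal decomposition of $\R^D$ into two summands such that each base space lies in one of them.
\\

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
Almost every orbit is regular, and by recurrence it hits each cylinder either never or infinitely often. By Theorem~\ref{thm:codim} it suffices to show the following. If a family $\mathcal I$ of cylinders is not transitive, then the set $E$ of orbits that hit exactly the cylinders in $\mathcal I$ is null.

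\medskip\noindent{\bf Case 1: the graph of $\mathcal I$ is disconnected.}
Take two of its components. On $E$, each of them moves as an autonomous system in the rectangle, with normalized state $y_i$ and speed $\lambda_i$.

Almost surely each of the two groups hits all four walls. For if a group never hits the left wall, say, then its horizontal momentum never increases. By recurrence this momentum is constant. It is then zero, because the rectangle is bounded, and this is a null event.

So the left and right walls are joined by a path built from the first group: pieces of trajectories of its centers, and radii to its points of contact. A similar path for the second group joins the top and bottom walls. These two paths meet. Each point of either path is interior to a disc, or is a point where a disc touches another disc or a wall. In each case, some position of an open disc of the first group overlaps some position of an open disc of the second group, possibly at different times.

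Hence the two orbits visit open sets $U_1$ and $U_2$ respectively, such that the groups overlap throughout $U_1 \times U_2$. Almost every orbit visits each open set that it meets with positive frequency. Let $t_n \to \infty$ be times at which the second group is in $U_2$. In any interval of speeds $\lambda_1$, the proportion for which the first group is in $U_1$ at time $t_n$ tends to a positive constant that does not depend on the interval. These speeds do not occur in $E$. So the speeds $\lambda_1$ that do occur form a null set, and $E$ is null.

\medskip\noindent{\bf Case 2: the graph of $\mathcal I$ is connected.}
Base spaces whose pairs share exactly one disc are not orthogonal. As $N \geq 3$, the family can then fail to be transitive only because its base spaces do not span $\R^D$. So the axes have a common non-zero vector $u$. The axes are defined coordinate by coordinate, so we may take $u_i = \pm e_1$ for all $i$, after interchanging the two coordinates if necessary.

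Adding $su$ to the velocity turns an orbit $x(t)$ of the billiard with cylinders $\mathcal I$ into the orbit $x(t) + stu$ of that billiard. Almost every orbit in $E$ has a collision, on some $C_{ij}^\sigma$, at which the first coordinate of $x_i - \sigma x_j$ is non-zero. By recurrence there are $\eta > 0$ and times $t_n \to \infty$ of collisions on this cylinder at which that coordinate has absolute value at least $\eta$.

Adding $su$ leaves this coordinate unchanged, and shifts the first coordinate of $x_i + \sigma x_j$ by $\pm 2st_n$. When the latter is within $\eta$ of zero modulo the period, the configuration lies inside $C_{ij}^{\sigma'}$, where $\sigma'$ differs from $\sigma$ in its first entry. Such a value of $s$ does not give a point of $E$. In every interval of values $s$, this happens for a proportion that tends to a positive constant, independent of the interval, as $n \to \infty$. So almost no point of $E$ is a density point of $E$ along its line in the direction $(0,u)$. Hence $E$ is null.
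\end{proof}

\end{document}
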